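\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\op}{\operatorname}
\newcommand{\sD}{\mathscr D}
\newcommand{\sO}{\mathscr O}
\newcommand{\sG}{\mathscr G}
\newcommand{\sN}{\mathscr N}
\newcommand{\sU}{\mathscr U}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sL}{\mathscr L}
\newcommand{\sT}{\mathscr T}
\newcommand{\sP}{\mathscr P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Bun}{\op{Bun}}
\newcommand{\Rep}{\op{Rep}}
\newcommand{\Vect}{\op{Vect}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\Cone}{\op{Cone}}
\newcommand{\Fib}{\op{Fib}}
\newcommand{\Kos}{\op{Kos}}
\newcommand{\QCoh}{\op{QCoh}}
\newcommand{\Dmod}{\op{D-mod}}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
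\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Spectral decomposition of metaplectic D-modules]{Spectral decomposition of metaplectic D-modules with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve in characteristic zero, $G$ a reductive group, and $\sG$ a factorization gerbe on its affine Grassmannian. We prove that the category of $\sG$-twisted D-modules on the stack of $G$-bundles with any level structure is generated by Hecke eigensheaves defined over extensions of the ground field. Their eigenvalues are local systems for the metaplectic dual group, possibly with irregular singularities. This proves the vanishing conjecture of Gaitsgory--Lysenko \cite{GL16} together with its extension to arbitrary ramification.
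\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This paper concerns the passage from automorphic objects to spectral parameters in the de Rham version of the metaplectic Langlands program. We allow any metaplectic parameter and any depth of ramification.

\smallskip

We begin by recalling what is expected and what is known.

\subsection{Metaplectic parameters and their duals}

\subsubsection{} Brylinski--Deligne \cite{BD01} construct covers of ad\`elic groups from central extensions of a reductive group $G$ by $\mathbf K_2$. Over a curve $X$, Tao--Zhao \cite{TZ19} identify these extensions with factorization line bundles on the affine Grassmannian. Taking roots of such a line bundle gives a factorization gerbe, and factorization gerbes are the parameters of the geometric theory of Gaitsgory--Lysenko \cite{GL16}.

A factorization gerbe $\sG$ descends to $\Bun_G$, where it twists the category of D-modules. It also determines a reductive group $H$, its \emph{metaplectic dual group}. By the twisted Satake equivalence \cite{FL10, Re12, GL16, Zh24}, representations of $H$ act on twisted D-modules by Hecke functors. The first goal of the theory is to diagonalize these functors.

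\subsubsection{} Let $X$ be a smooth, projective, connected curve over an algebraically closed field $k$ of characteristic zero. Fix an effective divisor $N$ and a nonempty affine open $U\subset X-N$. The main case is $U=X-N$. Write $\Bun_{G,N}$ for the stack of $G$-bundles trivialized along $N$, and set
$$
\bC:=\Dmod_{\sG}(\Bun_{G,N}).
$$
The Hecke functors at points of $U$ assemble into an action of the symmetric monoidal category $\bA:=\Rep(H)_{\op{Ran}(U)}$ on $\bC$. On the spectral side, there is a symmetric monoidal functor
$$
\op{Loc}:\bA\rightarrow\QCoh(\op{LocSys}_H(U)).
$$

Let $K/k$ be a field extension and $\tau$ an $H$-local system on $U_K$, i.e., an $H$-bundle with connection. We write $a_\tau\in\Vect_K$ for the fiber of $\op{Loc}(a)$ at $\tau$. A \emph{Hecke eigensheaf} with eigenvalue $\tau$ is the image of $K$ under a continuous $\bA$-linear functor $\Vect_K\rightarrow\bC$, where $\bA$ acts on the source through $a\mapsto a_\tau$. This is the usual notion, with all its compatibilities, over the field $K$.

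\subsection{Spectral decomposition}

\subsubsection{} For $\sG$ trivial and $N=0$, Drinfeld and Gaitsgory proved that the Hecke action along $X$ factors through $\QCoh(\op{LocSys}_{\check G}(X))$, see \cite[Theorem 4.5.2]{Ga15}. This \emph{generalized vanishing theorem} grew out of \cite{FGV02, Ga04}, and it underlies the construction of the geometric Langlands functor. F\ae rgeman \cite{Fa24} treats tame ramification with fixed eigenvalues of monodromy, conditionally on a tamely ramified factorizable Satake functor. Both proofs rest on the center of the Kac--Moody algebra at the critical level, which disappears at other levels.

\subsubsection{} Gaitsgory--Lysenko conjectured that the vanishing theorem holds for every $\sG$ when $N=0$. Park \cite{Pa26} has proved the Betti version of their conjecture, following Nadler--Yun \cite{NY19}. In the Betti setting, as in the restricted setting of \cite{AGKRRV}, one works with sheaves whose Hecke transforms are locally constant along the curve. The Hecke transforms of a general D-module are not even holonomic.

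\subsubsection{} Over function fields, V.~Lafforgue \cite{La18} decomposes cusp forms of arbitrary level according to Langlands parameters, and Zhao \cite{Zh24} does so for covering groups. We prove a de Rham counterpart of the latter theorem, which is not limited to cuspidal objects.

\subsection{Main result}

\subsubsection{} The following statement is deduced from Theorem \ref{thm-main} in the main text.

\begin{thmx}\label{thmx-main}
For any $G$, $\sG$, and $N$, the category $\Dmod_{\sG}(\Bun_{G,N})$ is generated under colimits by Hecke eigensheaves. More precisely, every object $c$ lies in the subcategory generated by Hecke eigensheaves of the form $a\cdot c$, with $a\in\bA$. Their eigenvalues can be taken to have irregularity bounded independently of $c$.
\end{thmx}

Thus every cocomplete subcategory stable under $\bA$ is generated by the eigensheaves it contains. Field extensions are unavoidable: for $G=\mathbb G_m$ and trivial $\sG$, the eigensheaves defined over $k$ generate only ind-holonomic objects.

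\subsubsection{} If $c$ is an eigensheaf with eigenvalue $\tau$, then $a\cdot c\cong a_\tau\otimes_Kc$. Since $\bA$ is commutative, Theorem \ref{thmx-main} has the following immediate consequence.

\begin{corx}\label{corx-vanishing}
Let $a\in\bA$ and $c\in\bC$. Then $a\cdot c=0$ if and only if $a_\tau=0$ for the eigenvalue $\tau$ of every nonzero eigensheaf in the $\bA$-submodule generated by $c$. In particular, the kernel of $\op{Loc}$ acts by zero on $\bC$.
\end{corx}

For example, let $E_V$ be the Hecke functor attached to a representation $V$, and let $M$ be an irreducible connection on $U$ of rank greater than $\dim V$. Then the averaging functor $\Sym^d\Gamma_{\op{dR}}(U,E_V\otimes M)$ vanishes on $\bC$ for $d\gg0$. Indeed, for the eigenvalues $\tau$ of Theorem \ref{thmx-main}, the complex $\Gamma_{\op{dR}}(U,V_\tau\otimes M)$ lies in degree $1$ and has bounded dimension.

\subsubsection{} When $N=0$ one can let the Hecke functors act along all of $X$. The local systems are then twisted by a gerbe $\sG_Z$ banded by the center of $H$, and $\op{Loc}$ is a Verdier quotient \cite[\S8]{GL16}. In \S\ref{sec-unramified} we deduce the conjecture of \emph{op.cit.}~in its original form.

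\begin{corx}\label{corx-unramified}
The Hecke action on $\Dmod_{\sG}(\Bun_G)$ factors through $\QCoh(\op{LocSys}_H^{\sG_Z}(X))$.
\end{corx}

For an affine curve, we do not know whether $\op{Loc}$ is a quotient functor, even after bounding the irregularity. Accordingly, we do \emph{not} claim an action of $\QCoh(\op{LocSys}_H(U))$ on $\bC$. We also make no attempt to find the sharp bound on irregularity.

\subsection{Our strategy}

\subsubsection{} The proof uses neither Kac--Moody algebras nor Eisenstein series. Fix a faithful representation of $H$ and let $E$ be its Hecke functor. We regard $E$ as a connection on $U$ whose coefficients are functors. To diagonalize it, we look for differential equations with scalar coefficients that are satisfied by its sections.

\smallskip

\textbf{Step 1:} We establish two finiteness properties of $E$: it has no singularities on $U$, and its poles along $X-U$ are bounded. This occupies \S\ref{sec-finite}, the only section which uses the geometry of $\Bun_{G,N}$.

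\smallskip

\textbf{Step 2:} The cokernel of a differential operator of degree $m$ on an ordinary connection has dimension $O(m)$. In \S\ref{sec-wedge} we prove the same for $E$, in the sense that an exterior power of the cokernel vanishes. To do so, we degenerate the operator to multiplication by a function, as one does in the theory of de Rham $\varepsilon$-factors \cite{BBE02}. A duality argument takes the place of Nakayama's lemma.

\smallskip

\textbf{Step 3:} The space of operators of degree $m$ has dimension of order $m^2$. Comparing the two growth rates, in the spirit of Bernstein's theory of holonomic modules, we show in \S\ref{sec-main} that some operator has a solution. Induction on the rank then makes $E$ ``locally'' an ordinary connection. The use of local arguments in a tensor category follows Deligne \cite{De02}. The Koszul objects which appear are relatives of Beilinson's spectral projector, see \cite{AGKRRV}.

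\subsection{Notations and conventions}\label{sec-notations}

\subsubsection{} We work with cocomplete DG categories over $k$, and all functors are derived. For a commutative $k$-algebra $R$, a subscript $R$ denotes the category of $R$-modules, as in $\bC_R$. The subcategory \emph{generated} by a collection of objects is its closure under shifts and colimits. Objects defined over a field extension are regarded, for this purpose, as objects over the base by restriction of scalars. A \emph{connection} is a D-module which is coherent over the structure sheaf.

\subsubsection{} The group $G$ is connected and $\sG$ is banded by a finite subgroup of $k^\times$. We absorb the critical twist of \cite{GL16} into $\sG$. Twisted D-modules form a direct summand of the category of D-modules on the total space of the gerbe, which is a smooth algebraic stack. By \cite{DG13}, over any quasi-compact open substack, twisted D-modules are compactly generated and twisted quasi-coherent sheaves are generated by perfect complexes.

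\subsubsection{} Let $\sO$, $\omega$, and $\sD$ denote the global functions, $1$-forms, and differential operators on $U$. An object $F$ of $\bB\otimes\Dmod(U)$ is a left $\sD$-module in $\bB$. We write $\Gamma(F)\in\bB$ for its underlying object and $F_y:=\sO/\mathfrak m_y\otimes_{\sO}\Gamma(F)$ for its fiber at $y\in U(k)$.

The category $\bA$ is the universal symmetric monoidal category equipped with a symmetric monoidal functor
\begin{equation}\label{eq-universal}
\Rep(H)\rightarrow\bA\otimes\Dmod(U),\qquad V\mapsto E_V.
\end{equation}
An action of $\bA$ on $\bC$ amounts to a compatible system of monoidal functors $\Rep(H)^{\otimes I}\rightarrow\op{End}(\bC)\otimes\Dmod(U^I)$, see \cite[\S8, \S11]{AGKRRV}. Ours is given by the metaplectic Satake functor of \cite[\S9]{GL16}, after trivializing $\sG_Z$ over the affine curve $U$.\footnote{The Satake functor involves a commutativity constraint modified by a central element $\epsilon$ with $\epsilon^2=1$. Placing the $(-1)$-eigenspace of $\epsilon$ in odd degree gives a symmetric monoidal functor from $\bA$ to its modified version tensored with super vector spaces. Forgetting parity is a monoidal functor, so we obtain an action of $\bA$.}

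We use only the following description of this action. The functor $E_V$ is the integral transform along the Hecke stack whose kernel comes from a regular holonomic twisted D-module on the local Hecke stack over $U$. This D-module is supported on finitely many Schubert strata, and the cohomologies of its $!$-restrictions to the strata are twisted connections.

\subsubsection{} Let $\bC^{\op{qc}}\subset\bC$ consist of the objects which are $*$-extended from the preimage of a quasi-compact open $\sU\subset\Bun_G$. By base change, $E_V$ takes objects extended from $\sU$ to objects extended from a larger quasi-compact open, which depends only on $\sU$ and $V$. Likewise, the restriction of $E_V\cdot c$ to a quasi-compact open depends only on the restriction of $c$ to a larger one.

\subsubsection{} A \emph{functional} on $\bC$ is a functor $h=\op H^i\Gamma(Y,-)$, where $Y$ is an affine scheme smooth over $\Bun_{G,N}$, with a trivialization of $\sG$, and $\Gamma$ denotes sections of the underlying quasi-coherent complex. Functionals commute with filtered colimits and are jointly conservative.

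\subsubsection{} We fix a faithful representation $V$ of dimension $n\geq1$ and put $E:=E_V$. Its dual is $E^\vee=E_{V^\vee}$. We also fix a nonzero vector field $\delta$ on $U$, and a function $z\in\sO$ with a pole at each point of $S:=X-U$. Its degree, as a map to $\mathbb P^1$, is denoted by $\deg z$.

\section{Finiteness properties of Hecke functors}\label{sec-finite}

In this section, we show that $E$ resembles a connection in two respects, first on $U$ and then along $S$.

\subsection{Behavior on $U$}

\subsubsection{} Let $K/k$ be a field extension. Call a $\sD_K$-module \emph{nonsingular} if each of its holonomic submodules is a connection. No finite generation is assumed.

\begin{lem}\label{lem-nonsingular}
Let $\sN$ be nonsingular and $y\in U(k)$.
\begin{enumerate}[(a)]
\item $\sN$ is torsion-free over $\sO_K$.
\item If $\sN'\subset\sN$ is a union of holonomic submodules, then $\sN/\sN'$ is nonsingular and $\sN'_y\rightarrow\sN_y$ is injective.
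\item Let $L\in\sD_K$ have order $l$, with principal symbol nonzero at $y$. Then $L$ is injective on $\mathfrak m_y^l\sN$.
\end{enumerate}
\end{lem}
\begin{proof}
A torsion element generates a holonomic module with finite support, whence (a). In (b), a holonomic submodule of $\sN/\sN'$ is the image of a finitely generated submodule of $\sN$, each of whose elements is killed by a nonzero operator. That submodule is holonomic, hence a connection. The injectivity follows from (a) for $\sN/\sN'$.

For (c), suppose $v\in\mathfrak m_y^l\sN$ and $Lv=0$. Then $\sD_Kv$ is a connection. Its fiber at $y$ is spanned by the derivatives of $v$ of order less than $l$, and these lie in $\mathfrak m_y\sN$. By (b) the fiber is zero, so $v=0$.
\end{proof}

\begin{prop}\label{prop-nonsingular}
For every $c\in\bC_K$ and every functional $h$, the $\sD_K$-modules $h(\Gamma(E)\cdot c)$ and $h(\Gamma(E^\vee)\cdot c)$ are nonsingular.
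\end{prop}
\begin{proof}
It suffices to treat $E$, and we may assume $K$ algebraically closed. Let $f:Y\rightarrow\Bun_{G,N}$ define $h$, and let $\Lambda$ be the ring of differential operators on $Y$. For $F\in\Dmod(Y)_K\otimes\QCoh(U)$, duality gives
$$
\Hom(f^*(E\cdot c),F)\cong\Hom(c,\Gamma(E^\vee\otimes_{\sO}f_*F)).
$$
The object $\Gamma(E^\vee\otimes_{\sO}f_*F)$ depends continuously on $F$ and is extended from a fixed quasi-compact open $\sU$. So $f^*(E\cdot c)$ depends only on $c|_{\sU}$, and it is a perfect $\Lambda\otimes\sO_K$-module if $c|_{\sU}$ is compact. The ring $\Lambda\otimes\sO_K$ is Noetherian. Hence, for any $c$, the module $h(\Gamma(E)\cdot c)$ is a filtered union of $\Lambda\otimes\sD_K$-submodules $\sN$ which are finitely generated over $\Lambda\otimes\sO_K$.

Let $M$ be a holonomic $\sD_K$-submodule of such an $\sN$, and $M_0\subset M$ a simple submodule. The evaluation map embeds $\Hom_{\sD_K}(M_0,\sN)\otimes_KM_0$ in $\sN$ as a $\Lambda\otimes\sD_K$-submodule. This submodule is finitely generated over $\Lambda\otimes\sO_K$, which forces $M_0$ to be finitely generated over $\sO_K$. Dividing $\sN$ by it, we conclude by induction on the length of $M$.
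\end{proof}

\subsection{Behavior along $S$}

\subsubsection{} Given an integer $w\geq1$, define
$$
P_m:=\op{span}_k\{z^i\delta^j\ :\ i,j\geq0,\ i+wj\leq m\}\subset\sD.
$$
These monomials are linearly independent, so
\begin{equation}\label{eq-quadratic}
\dim P_m\geq m^2/2w.
\end{equation}
Call an element of $P_m\otimes R$ \emph{monic} if its coefficient of $z^m$ is $1$. A monic operator stays monic when $w$ is decreased.

\subsubsection{} For $b\in\bC$, put
$$
\widehat b:=\lim_i\,b\otimes(\sO_X/\sO_X(-iS)),\qquad b^\infty:=\underset{j}{\op{colim}}\ \widehat b(jS).
$$
Thus $b^\infty$ is the sum over $S$ of Laurent series with coefficients in $b$. It is an object of $\bC\otimes\Dmod(U)$. If $b$ is extended from $\sU$, then so are $\widehat b$ and $b^\infty$.

\begin{prop}\label{prop-poles}
There is an integer $w$ with the following property. For every commutative $k$-algebra $R$ and every $b\in\bC_R^{\op{qc}}$, all monic operators act invertibly on the right $\sD_R$-module $\omega\otimes_{\sO}E^\vee\otimes_{\sO}b^\infty$.
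\end{prop}
\begin{proof}
The kernel of $E^\vee$ is a finite iterated extension of shifts of objects $j_*\sL$, where $j$ is the inclusion of a Schubert stratum and $\sL$ is a twisted connection with regular singularities. So we may replace $E^\vee\otimes_{\sO}-$ by the endofunctor $\Phi$ of $\bC\otimes\Dmod(U)$ with kernel $j_*\sL$. For $e\geq1$, let $\sD_{(e)}$ be the sheaf of algebras on $X$ generated by $\sO_X$ and $T_X(-eS)$.

\smallskip

\textbf{Step 1.} Choose a log resolution of the Schubert variety which is equivariant for the arc group and for changes of coordinate. It gives a correspondence
$$
\Bun_G\times X\xleftarrow{\ p\ }\sY\xrightarrow{\ q\ }\Bun_G\times X
$$
over $X$. Both maps are smooth and proper, and the boundary $\partial$ of the stratum has normal crossings relative to both. Here $p$ is the source and $q$ the target. Over $U$, choose a logarithmic extension $\sL_0$ of $\sL$ across $\partial$ from which $j_*\sL$ is induced, and extend it to a torsion-free coherent sheaf across $S$. We make these choices on the local Hecke stack and pull them back to $\sY$.

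Let $\pi:\Bun_{G,N}\rightarrow\Bun_G$ be the projection. It is a torsor under the group of maps from $N$ to $G$. Its pullbacks along $p$ and $q$ are identified over $\sY|_U$. Let $\sT$ be the sheaf of vector fields on $\sY$ which are tangent to $\partial$ and to the fibers of $q:\sY\rightarrow\Bun_G$. The pullback along $q$ has a tautological flat connection in the directions of $\sT$. We therefore obtain a map of Lie algebroids
\begin{equation}\label{eq-atiyah}
\sT|_U\rightarrow\op{At}|_U,
\end{equation}
where $\op{At}$ is the Atiyah algebroid of the pullback along $p$.

The poles of \eqref{eq-atiyah} along $S$ are bounded uniformly on $\sY$. Indeed, in a faithful representation of $G$, the modification and its inverse have poles of bounded order along the graph of the moving point. Restrict them to $N$ and trivialize the two torsors locally on $\sY$. The identification becomes a matrix $g$ such that $g^{\pm1}$ has poles of bounded order along $S$, and the same then holds for $g^{-1}dg$.

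We may thus fix $e\geq1$ such that $\sT(-eS)$ maps to $\op{At}$ and preserves $\sL_0$ on all of $\sY$.

\smallskip

\textbf{Step 2.} Suppose $b$ is extended from $\sU$. Choose a quasi-compact open $\sU'$ with $p^{-1}(\sU\times X)\subset q^{-1}(\sU'\times X)$. Then $\Phi(b^\infty)$ is extended from $\sU'$. As $\pi$ is affine, it suffices to prove the assertion after applying the functors $\Gamma(\sU',F\otimes\pi_*(-))$. Here $\pi_*$ is the quasi-coherent direct image, and $F$ runs over perfect complexes on $\sU'$ twisted by $\sG^{-1}$.

Let $\sP$ be a $\sD_{(e)}$-module with values in $\bC$, extended from $\sU$. By Step 1, the algebroid $\sT(-eS)$ acts on
$$
q^*F\otimes\sL_0\otimes p^*\pi_*\sP.
$$
Form the de Rham complex of this module with respect to $\sT_0(-eS)$, where $\sT_0:=\ker(\sT\rightarrow T_X)$, and let $\Theta(\sP)$ be its direct image to $X$. The Gauss--Manin construction makes $\Theta(\sP)$ a $\sD_{(e)}$-module. Over $U$ we have formed the logarithmic de Rham complex relative to $q$, so up to a shift
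$$
\Theta(\sP)|_U\cong\Gamma(\sU',F\otimes\pi_*\Phi(\sP|_U)).
$$

As an $\sO_X$-module, $\Theta(\sP)$ has a finite filtration by the degree of forms. Since $p$ is smooth and proper, the projection formula identifies the graded pieces with $\Gamma(\sU,F_j\otimes\pi_*\sP)$, for certain perfect complexes $F_j$ on $\sU\times X$. Consequently $\Theta$ is $\QCoh(X)$-linear and commutes with limits. In particular, $\Theta(\widehat b)$ is complete along $S$.

\smallskip

\textbf{Step 3.} Choose $w$ so that $z^{1-w}\delta$ belongs to $T_X(-eS)$ near $S$. Let $t$ be a uniformizer at a point of $S$. Since $e\geq1$, the ideal $t\sD_{(e)}$ is two-sided. For every monomial $z^i\delta^j\neq z^m$ of $P_m$, we have near this point
$$
z^{i-m}\delta^j\in z^{i-m+(w-1)j}\sD_{(e)}\subset t\sD_{(e)}.
$$
A monic operator therefore has the form $z^m(1+\beta)$ with $\beta\in t\sD_{(e)}\otimes R$. The element $1+\beta$ is a unit modulo each power of $t$. So it acts invertibly on the complete module $\omega_X\otimes\Theta(\widehat b)$, and on its restriction to $U$. On the latter, $z$ is invertible as well.
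\end{proof}

\subsubsection{} From now on, we fix $w$ as in Proposition \ref{prop-poles}. For $L\in\sD_R$, define objects of $\bA_R$ by
$$
W(L):=\Cone\big(L\ \text{on}\ \Gamma(E)\otimes R\big),\qquad W'(L):=\Cone\big(L\ \text{on}\ \Gamma(\omega\otimes_{\sO}E^\vee)\otimes R\big).
$$
In the second formula, $L$ acts on the right.

\begin{lem}\label{lem-adjoint}
If $L$ is a product of monic operators, then $W'(L)$ is right adjoint to $W(L)$ as an endofunctor of $\bC_R^{\op{qc}}$.
\end{lem}
\begin{proof}
The right adjoint of $\Gamma(E)$ sends $b$ to $\Gamma(E^\vee\otimes_{\sO}\Hom_k(\sO,b))$. The duality between $E$ and $E^\vee$ is horizontal, so the right $\sD$-action which this functor acquires by adjunction is the tensor product action. The right adjoint of $W(L)$ is the fiber of $L$ on it.

The residue theorem gives a topologically split exact sequence $0\rightarrow\omega\rightarrow\omega\otimes_{\sO}k^\infty\rightarrow\Hom_k(\sO,k)\rightarrow0$ of Tate vector spaces, compatible with the right $\sD$-actions. Its completed tensor product with $b$ is a triangle
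$$
\omega\otimes b\rightarrow\omega\otimes_{\sO}b^\infty\rightarrow\Hom_k(\sO,b).
$$
Apply $E^\vee\otimes_{\sO}-$. By Proposition \ref{prop-poles}, $L$ is invertible on the middle term. So its fiber on the third term is its cone on the first.
\end{proof}

\section{Vanishing of exterior powers}\label{sec-wedge}

In this section, we bound the rank of the cokernel of a differential operator on $E$. The bound is linear in the degree of the operator.

\subsection{Statement}

\subsubsection{} Fix $m\geq1$ and $y\in U(k)$. Put
$$
u:=z-z(y),\qquad r:=3mn\deg z,
$$
and for $L\in P_m\otimes R$ put $L^\sharp:=u^mLu^m$. The factors $u^m$ remove the solutions of $L$ and of its formal adjoint.

\begin{thm}\label{thm-wedge}
Let $K/k$ be a field extension. Suppose the principal symbol of $L\in P_m\otimes K$ is nonzero at $y$. Then $\Lambda^{r+1}W(L^\sharp)$ acts by zero on $\bC_K$.
\end{thm}

\subsection{Families of operators}

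\subsubsection{} Let $R$ be $K[\varepsilon]$ or a localization of it. Call $L\in P_m\otimes R$ \emph{good} if each of its specializations to a field $K'$ is either a nonzero function, or has principal symbol nonzero at $y$.

Operators in $P_m$ have order at most $m$. By Lemma \ref{lem-nonsingular}(a) and (c), each specialization of $L^\sharp$ is then injective on every nonsingular $\sD_{K'}$-module $\sN$. It is also injective on the right module $\omega\otimes_{\sO}\sN$, by the same argument for the formal adjoint.

\begin{lem}\label{lem-torsion-free}
Let $L$ be good, and let $\Psi\in\bA_R$ be a tensor product of copies of $W(L^\sharp)$ and $W'(L^\sharp)$. Then $h(\Psi\cdot(c\otimes_KR))$ is torsion-free over $R$, for every $c\in\bC_K$ and every functional $h$.
\end{lem}
\begin{proof}
We induct on the number of factors. Suppose $\Psi=W(L^\sharp)\otimes_R\Psi_1$; the other case is identical. Put $b:=\Psi_1\cdot(c\otimes_KR)$ and $\sN:=h(\Gamma(E)\cdot b)$. The induction hypothesis, applied to $\Gamma(E)\cdot c$, shows that $\sN$ is torsion-free over $R$ for every $h$. Hence, for each residue field $K'$ of $R$, including the generic one,
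$$
\sN\otimes_RK'=h(\Gamma(E)\cdot(b\otimes_RK')).
$$
This module is nonsingular by Proposition \ref{prop-nonsingular}, so $L^\sharp$ is injective on it. It follows that $L^\sharp$ is injective on $\sN$ with torsion-free cokernel. As this holds for all $h$, the cokernel is $h(W(L^\sharp)\cdot b)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-wedge}}

\subsubsection{The monic case} Suppose that $L$ is monic. Let $R=K[\varepsilon]$ and consider
$$
L_\varepsilon:=z^m+\varepsilon(L-z^m).
$$
This operator is monic and good. Write $W$ and $W'$ for the objects attached to $L_\varepsilon^\sharp$, and put $Q:=\Lambda^{r+1}W\in\bA_R$.

The reduction of $W$ modulo $\varepsilon$ is the cone of the function $u^{2m}z^m$ on $\Gamma(E)$. It is an iterated extension of $3m\deg z$ fibers of $E$. Each fiber is killed by $\Lambda^{n+1}$, because \eqref{eq-universal} is symmetric monoidal. Therefore $Q$ vanishes modulo $\varepsilon$. In other words, $\varepsilon$ acts invertibly on $Q$.

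By Lemma \ref{lem-adjoint}, the endofunctor $Q$ of $\bC_R^{\op{qc}}$ has a right adjoint $Q'$, which is a direct summand of $(W')^{\otimes(r+1)}$. Take $c\in\bC_K^{\op{qc}}$ and put $b:=Q\cdot(c\otimes_KR)$. The counit
\begin{equation}\label{eq-counit}
QQ'(b)\rightarrow b
\end{equation}
has a section, by the triangle identity. We will show that every functional $h$ sends it to zero.

\subsubsection{} Let $b[\varepsilon']$ denote the free $R$-module on the object of $\bC_K$ underlying $b$, with the new variable written as $\varepsilon'$. There is a triangle in $\bC_R$:
$$
b[\varepsilon']\xrightarrow{\varepsilon'-\varepsilon}b[\varepsilon']\rightarrow b.
$$
Naturality of the counit gives a commutative square:
$$
\begin{array}{ccc}
h(QQ'(b[\varepsilon']))&\longrightarrow&h(b)[\varepsilon']\\
\downarrow&&\downarrow\\
h(QQ'(b))&\longrightarrow&h(b).
\end{array}
$$
The top arrow is zero, since $\varepsilon'$ is invertible on its source and no nonzero polynomial is divisible by all powers of $\varepsilon'$.

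To see that the left arrow is surjective, it suffices to show that $\varepsilon'-\varepsilon$ is injective on its source for all $h$. That source is a direct summand of
$$
\sN:=h\big((W\otimes W')_{\varepsilon'}^{\otimes(r+1)}\cdot W_\varepsilon^{\otimes(r+1)}\cdot c[\varepsilon,\varepsilon']\big),
$$
where the subscripts indicate the variable used in each factor. The factors commute, so $\sN$ is torsion-free over $K[\varepsilon]$ by Lemma \ref{lem-torsion-free}. The same lemma over the field $K(\varepsilon)$ shows that $\sN\otimes_{K[\varepsilon]}K(\varepsilon)$ is torsion-free over $K(\varepsilon)[\varepsilon']$. Hence $\varepsilon'-\varepsilon$ is injective on $\sN$.

We conclude that $h$ kills \eqref{eq-counit}, so $b=0$. Setting $\varepsilon=1$, we see that $\Lambda^{r+1}W(L^\sharp)$ kills $\bC_K^{\op{qc}}$. For a general $c$, the restriction of $\Lambda^{r+1}W(L^\sharp)\cdot c$ to a quasi-compact open depends only on the restriction of $c$ to a larger one. So it vanishes as well.

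\subsubsection{The general case} Let $R$ be the local ring of $K[\varepsilon]$ at the origin, and put $L_\varepsilon:=L+\varepsilon z^m$. This operator is good. Over $K(\varepsilon)$, it is a nonzero scalar multiple of a monic operator whose principal symbol is nonzero at $y$. For $c\in\bC_K$, the module
$$
h\big(\Lambda^{r+1}W(L_\varepsilon^\sharp)\cdot(c\otimes_KR)\big)
$$
is torsion by the monic case and torsion-free by Lemma \ref{lem-torsion-free}. It is therefore zero for all $h$, and we finish by reducing modulo $\varepsilon$. \qed(Theorem \ref{thm-wedge})

\section{The main theorem}\label{sec-main}

In this section, we prove Theorem \ref{thmx-main}. Using \eqref{eq-quadratic}, we fix $m$ so large that
\begin{equation}\label{eq-count}
d:=r+1<\dim P_m.
\end{equation}
The Newton polygons of the nonzero operators $L\in P_m\otimes K$ are bounded independently of $K$. We fix a bound $s_0$ for the slopes along $S$ of all the modules $\sD_K/\sD_KL$.

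\subsection{Statement and reduction}

\subsubsection{} A \emph{test category} consists of a field extension $K/k$, a symmetric monoidal category $\bB$ under $\bA_K$, and a continuous $\bA$-linear functor $\varpi:\bB\rightarrow\bC$. We require that an object $F$ vanish whenever $\varpi(F\otimes b)=0$ for all $b\in\bB$. This can always be arranged by dividing $\bB$ by the ideal of such $F$, and we do so without comment.

A \emph{functional} on $\bB$ is a functor $F\mapsto h(\varpi(F\otimes b))$, where $b\in\bB$ and $h$ is a functional on $\bC$. We denote it again by $h$. These functors are jointly conservative. Since $\varpi$ lifts to an $\bA_K$-linear functor to $\bC_K$, the previous sections show:
\begin{enumerate}[(a)]
\item the $\sD_K$-module $h(E):=h(\Gamma(E))$ is nonsingular for every $h$;
\item $\Lambda^dW(L^\sharp)=0$ in $\bB$, for $L$ and $y$ as in Theorem \ref{thm-wedge}.
\end{enumerate}

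If a morphism of $\bB$ is injective under all functionals, then so is its tensor product with any object, and hence so are its exterior powers. The same holds for surjectivity.

\subsubsection{} A \emph{refinement} of $\bB$ is a test category $(K',\bB',\varpi\circ\rho)$, where $K'$ extends $K$, the category $\bB'$ is symmetric monoidal under $\bB\otimes_KK'$, and $\rho:\bB'\rightarrow\bB$ is continuous and $\bB$-linear. A family of refinements is a \emph{cover} if the images of the functors $\rho$ generate $\bB$. In that case, each $F\in\bB$ lies in the subcategory generated by the objects $\rho(F\otimes b')$.

Covers can be composed. We say that a statement holds \emph{locally} if it holds on each member of a cover. Objects, morphisms, and functors with values in $\bB$ or $\bB\otimes\Dmod(U)$ are \emph{constant} if they come from $\Vect_K$ or $\Dmod(U_K)$.

\begin{thm}\label{thm-main}
In any test category $\bB$, the symmetric monoidal functor $\Rep(H)\rightarrow\bB\otimes\Dmod(U)$ is locally isomorphic to the constant functor defined by an $H$-local system $\tau$, such that $V_\tau$ has slopes at most $s_0$.
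\end{thm}

\begin{proof}[Proof of Theorem \ref{thmx-main}]
Apply Theorem \ref{thm-main} to the test category obtained from $\bB=\bA$ and $\varpi(a)=a\cdot c$. On each member $\bB'$ of the resulting cover, the universal property of $\bA$ factors $\bA\rightarrow\bB'$ through the functor $a\mapsto a_\tau$ to $\Vect_{K'}$. So for every $b'\in\bB'$, the functor $\varpi\rho(-\otimes b'):\Vect_{K'}\rightarrow\bC$ is $\bA$-linear. Thus $\rho(b')\cdot c$ is an eigensheaf with eigenvalue $\tau$. The subcategory generated by these objects contains $\varpi(\one)=c$.
\end{proof}

\subsection{Constructions of refinements}

\subsubsection{}\label{sec-constant} Suppose that a commutative DG $K$-algebra $R$ maps to $\op{End}(\one_{\bB})$. Assume that $R$ admits a map to a Noetherian ring $R_0$, and is a finite iterated extension of complexes of $R_0$-modules. The derived category of $R_0$ is generated by its residue fields $K'$ \cite{Ne92}. So the categories $\bB\otimes_RK'$, with $\rho$ given by restriction of scalars, form a cover. On it, the given map factors through the ground field.

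\begin{lem}\label{lem-constant}
\begin{enumerate}[(a)]
\item Let $J$ be a finite-dimensional complex in degrees $-1$ and $0$. Every morphism $\one\rightarrow J\otimes\one$ is locally constant.
\item For $y\in U(k)$, the object $E_y$ is locally isomorphic to $\one^{\oplus n}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), take $R=\Sym(J^\vee)$, which is a polynomial ring tensored with a finite exterior algebra. For (b), evaluation at $y$ takes the algebra of functions on $H$ to a commutative algebra in $\bB$, over which $E_y$ is free. It contains $\one$ as a direct summand, so its category of modules is a cover.
\end{proof}

\subsubsection{} For a morphism $F_0\rightarrow F_1$ in $\bB$, the object $\Sym^l\Fib(F_0\rightarrow F_1)$ has a natural finite filtration with graded pieces
\begin{equation}\label{eq-graded}
\Sym^{l-i}F_0\otimes\Lambda^iF_1[-i],\qquad0\leq i\leq l.
\end{equation}
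Suppose $s:\one\rightarrow W$ is a morphism with $\Lambda^dW=0$. The map $\Fib(s)\rightarrow\one$ induces maps $\Sym^{l+1}\Fib(s)\rightarrow\Sym^l\Fib(s)$. By \eqref{eq-graded}, they are isomorphisms for $l\geq r$. We denote the stable value by $\Kos(s)$.

\begin{lem}\label{lem-koszul}
There is a refinement $\bB'$, with the same field $K$, in which $s$ is null and for which $\rho(\one)=\Kos(s)$.
\end{lem}
\begin{proof}
As $W$ need not be dualizable, we pass to opposite categories. Let $\bB_0\subset\bB$ be a small, stable, idempotent complete, symmetric monoidal full subcategory containing $W$. In $\op{Ind}(\bB_0^{\op{op}})$, we have a morphism $\one\rightarrow\Fib(s)$. The free commutative algebra on this pointed object is $\op{colim}_l\Sym^l\Fib(s)=\Kos(s)$. So $\Kos(s)$ is a commutative algebra in $\bB_0^{\op{op}}$, over which $\one\rightarrow\Fib(s)$ acquires a retraction.

Let $\bB_1^{\op{op}}$ be the smallest stable subcategory of $\Kos(s)$-modules containing the free modules on objects of $\bB_0^{\op{op}}$. We obtain a symmetric monoidal functor $\bB_0\rightarrow\bB_1$ which kills $s$. We also obtain a $\bB_0$-linear forgetful functor $\bB_1\rightarrow\bB_0$, sending $\one$ to $\Kos(s)$. Set
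$$
\bB':=\op{Ind}(\bB_1)\underset{\op{Ind}(\bB_0)}{\otimes}\bB,
$$
and let $\rho$ be induced by the forgetful functor.
\end{proof}

\subsubsection{} The next lemma will show that there are enough such refinements. By a \emph{point} of a $K$-vector space, we mean a nonzero vector defined over an extension of $K$.

\begin{lem}\label{lem-projective}
Let $P$ and $J$ be finite-dimensional $K$-vector spaces.
\begin{enumerate}[(a)]
\item Let $P\otimes F_0\rightarrow F_1$ be a morphism in $\bB$, and suppose $d<\dim P$. Then $\Sym^dF_0$ lies in the subcategory generated by the objects $\Sym^d\Fib(L:F_0\rightarrow F_1)$, for $L$ a point of $P$.
\item Let $s:J\otimes\one\rightarrow W$ be a morphism with $\Lambda^dW=0$. Then $\Sym^d\Fib(s)$ lies in the subcategory generated by the objects $\Kos(s(\varphi))$, for $\varphi$ a point of $J$. In particular, it vanishes if $J=0$.
\end{enumerate}
\end{lem}
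\begin{proof}
For a projective space $\mathbb P$, the category $\QCoh(\mathbb P)$ is generated by residue fields. So the direct image to $\bB$ of an object of $\bB\otimes\QCoh(\mathbb P)$ lies in the subcategory generated by its fibers.

For (a), let $\mathbb P$ be the space of lines in $P$, and apply this to
$$
\omega_{\mathbb P}\otimes\Sym^d\Fib(F_0\otimes\sO_{\mathbb P}\rightarrow F_1\otimes\sO_{\mathbb P}(1))[\dim\mathbb P].
$$
The $i$th graded piece \eqref{eq-graded} involves the line bundle $\sO_{\mathbb P}(i-\dim P)$, which is acyclic for $1\leq i\leq d$. The direct image is therefore $\Sym^dF_0$.

In (b), the case $J=0$ is clear. Otherwise, let $\mathbb P$ be the space of lines in $J$, and consider
$$
\omega_{\mathbb P}\otimes\Sym^d\Fib(\sO_{\mathbb P}(-1)\rightarrow W\otimes\sO_{\mathbb P})[\dim\mathbb P].
$$
The inclusion $\sO_{\mathbb P}(-1)\rightarrow J\otimes\sO_{\mathbb P}$ and the trace define a map from its direct image to $\Sym^d\Fib(s)$. By Serre duality, this map is an isomorphism on each graded piece.
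\end{proof}

\subsection{Proof of Theorem \ref{thm-main}: the representation $V$}

\subsubsection{} We first prove the assertion for the single object $E$.

\begin{prop}\label{prop-constant}
In any test category, $E$ is locally isomorphic to a constant connection of rank $n$ with slopes at most $s_0$.
\end{prop}

Say that $\bB$ has \emph{rank $i$} if it is given a connection $\sigma$ on $U_K$, of rank $i$ and with slopes at most $s_0$, together with a morphism $f:\sigma\rightarrow E$ whose fiber at some point of $U(k)$ is a split monomorphism. Every test category has rank $0$. It suffices to prove:
\begin{enumerate}[(i)]
\item if $i<n$, then $\bB$ is covered by refinements whose rank is greater than $i$ and at most $n$;
\item if $i=n$, then $f$ is an isomorphism.
\end{enumerate}
Put $E':=\Cone(f)$. The statements of \S\ref{sec-quotient} and \S\ref{sec-rank-bound} below apply to all refinements of $\bB$.

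\subsubsection{The quotient $E'$}\label{sec-quotient} Since $h(E)$ is torsion-free for all $h$, we have $h(E_y)=h(E)_y$. The map $\sigma\otimes h(\one)\rightarrow h(E)$ is injective on one fiber. By Lemma \ref{lem-nonsingular}(b), any connection contained in its kernel has zero fiber there. So the map is injective, and
$$
h(E')=h(E)/(\sigma\otimes h(\one))
$$
is nonsingular.

Let $y\in U(k)$ be arbitrary. By Lemma \ref{lem-constant}, locally $E_y$ and $f_y$ are constant. On a nonzero member of the cover, some $h(\one)$ is nonzero, so the matrix $f_y$ is injective by Lemma \ref{lem-nonsingular}(b). Thus $E'_y$ is locally a constant vector space of dimension $n-i$.

\subsubsection{Solutions with given initial value}\label{sec-rank-bound} Let $M$ be a holonomic $\sD_K$-module which is a connection near $y$. Define $W_y(M)\in\bB$ by the triangle
\begin{equation}\label{eq-initial}
\Hom_{\sD_K}(M,E')\rightarrow\Hom(M_y,E'_y)\xrightarrow{\ s_M\ }W_y(M).
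\end{equation}
A map $\varphi:M_y\rightarrow E'_y$ extends to a morphism $M\rightarrow E'$ precisely when $s_M(\varphi)$ is null.

\begin{lem}\label{lem-rank-bound}
Suppose the principal symbol of $L\in P_m\otimes K$ is nonzero at $y$. Then $\Lambda^dW_y(M)=0$ for every submodule or quotient $M$ of $\sD_K/\sD_KL$.
\end{lem}
\begin{proof}
Let $M(*y)$ be the localization of $M$ away from $y$. The localization triangle identifies $W_y(M)$ with $\Hom_{\sD_K}(M(*y),E')[1]$. No nonzero connection is a quotient of $M(*y)$, so $M(*y)$ has no nonzero map to a nonsingular module. Therefore
$$
h(W_y(M))=\op{Ext}^1_{\sD_K}(M(*y),h(E')),
$$
and this functor is exact in $M$. Exterior powers preserve injectivity and surjectivity under functionals, so it suffices to treat $M=\sD_K/\sD_KL$.

In this case, $W_y(M)$ is the cone of $L:\mathfrak m_y^l\otimes_{\sO}\Gamma(E')\rightarrow\Gamma(E')$, where $l\leq m$ is the order of $L$. We have morphisms
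$$
W(L^\sharp)\xleftarrow{\ u^m\ }W(Lu^m)\rightarrow W_y(M).
$$
Write $\sN=h(E)$ and $\sN'=h(E')$. By Lemma \ref{lem-nonsingular}, the functional $h$ takes them to
$$
\sN/u^mLu^m\sN\xleftarrow{\ u^m\ }\sN/Lu^m\sN\rightarrow\sN'/L\mathfrak m_y^l\sN'.
$$
The first map is injective and the second is surjective. As $\Lambda^dW(L^\sharp)=0$, the same holds for the other two objects.
\end{proof}

\subsubsection{Raising the rank}\label{sec-raising} Let $\mathbf J\subset\bB$ be the ideal generated by the images of all refinements whose rank is greater than $i$ and at most $n$. For $i=n$ it is zero. We claim that
\begin{equation}\label{eq-claim}
\Sym^d\Gamma(E')\in\mathbf J.
\end{equation}

\textbf{Step 1.} Apply Lemma \ref{lem-projective}(a) to the action map $P_m\otimes\Gamma(E')\rightarrow\Gamma(E')$, as we may by \eqref{eq-count}. After extending $K$, it remains to treat the objects
$$
\Sym^d\Hom_{\sD_K}(M,E'),\qquad M=\sD_K/\sD_KL,\quad0\neq L\in P_m\otimes K.
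$$
Choose $y\in U(k)$ at which the principal symbol of $L$ is nonzero. After passing to a cover, $E_y$, $f_y$, and $E'_y$ are constant. Now apply Lemma \ref{lem-projective}(b) to \eqref{eq-initial}, using Lemma \ref{lem-rank-bound}. After a further extension of $K$, it remains to treat the objects $\Kos(s_M(\varphi))$, for a nonzero linear map $\varphi:M_y\rightarrow E'_y$. If $i=n$, there is no such map and we are done.

\smallskip

\textbf{Step 2.} We may assume $\Kos(s_M(\varphi))\neq0$. The refinement given by Lemma \ref{lem-koszul} is then nonzero, and in it $\varphi$ extends to a morphism $M\rightarrow E'$. Choose a functional $h$ on this refinement and a nonzero element $\eta\in h(\one)$. We obtain a map of $\sD_K$-modules $M\rightarrow h(E')$, whose fiber at $y$ is $\varphi\otimes\eta$.

Let $\sigma_1$ be its image and $M_1$ its kernel. Since $h(E')$ is nonsingular, $\sigma_1$ is a connection whose fiber at $y$ injects into $h(E')_y$. Hence $\varphi$ factors through an injection $\varphi_1:\sigma_{1,y}\rightarrow E'_y$, and $\sigma_1\neq0$. This is a statement about $M$ and $\varphi$ alone, and we make no further use of this refinement.

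\smallskip

\textbf{Step 3.} There is a triangle $W_y(\sigma_1)\rightarrow W_y(M)\rightarrow W_y(M_1)$, whose first map carries $s_{\sigma_1}(\varphi_1)$ to $s_M(\varphi)$. It gives a triangle
$$
\Fib(s_{\sigma_1}(\varphi_1))\rightarrow\Fib(s_M(\varphi))\rightarrow W_y(M_1)[-1].
$$
Apply $\Sym^{2r}$. By Lemma \ref{lem-rank-bound}, we find that $\Kos(s_M(\varphi))$ has a filtration with graded pieces
$$
\Kos(s_{\sigma_1}(\varphi_1))\otimes\Lambda^jW_y(M_1)[-j],\qquad0\leq j\leq r.
$$
So it suffices to cover the refinement attached to $s_{\sigma_1}(\varphi_1)$ by refinements of rank $i+\op{rk}\sigma_1$.

In this refinement, $\varphi_1$ extends to a morphism $\sigma_1\rightarrow E'$. The composite $\sigma_1\rightarrow E'\rightarrow\sigma[1]$ is locally constant by Lemma \ref{lem-constant}(a), applied to the complex $\Hom_{\sD_K}(\sigma_1,\sigma[1])$. It then defines an extension $\sigma'$ of $\sigma_1$ by $\sigma$, and $f$ extends to a morphism $\sigma'\rightarrow E$ inducing $\sigma_1\rightarrow E'$. Its fiber at $y$ is a split monomorphism, because $f_y$ and $\varphi_1$ are. The slopes of $\sigma'$ are at most $s_0$, since $\sigma_1$ is a quotient of $M$. This proves \eqref{eq-claim}.

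\subsubsection{Proof of (i)} The functions on the smooth variety $U^{(d)}$ act on $\Sym^d\Gamma(E')$. Its fiber at a divisor of distinct points $y_1+\cdots+y_d$ is $E'_{y_1}\otimes\cdots\otimes E'_{y_d}$. By \eqref{eq-claim}, this fiber belongs to $\mathbf J$. By \S\ref{sec-quotient}, it is a nonzero constant vector space on each member of a cover. So $\mathbf J$ contains the images of the members of this cover, and $\mathbf J=\bB$.

\subsubsection{Proof of (ii)} Here $\Sym^d\Gamma(E')=0$. The map $U^d\rightarrow U^{(d)}$ is generically a torsor under the symmetric group, so $\Gamma(E')^{\otimes d}$ vanishes at the generic point of $U_K^d$.

Let $K'/K$ be an extension and $b\in\bB\otimes_KK'$. Every functional takes $E'\otimes b$ to a torsion-free $\sO_{K'}$-module, by \S\ref{sec-quotient}. Hence $E'\otimes b$ is zero as soon as it vanishes at the generic point of $U_{K'}$. Apply this with $K'=K(U^j)$, successively for $j=d-1,\ldots,0$. We obtain $\Gamma(E')^{\otimes d}=0$.

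Restricting to the diagonal shows that the $d$th tensor power of $E'$ in $\bB\otimes\Dmod(U)$ is zero. But $E'$ is dualizable, hence a retract of $E'\otimes_{\sO}E'\otimes_{\sO}E'^\vee$. It follows that $E'=0$. \qed(Proposition \ref{prop-constant})

\subsection{Proof of Theorem \ref{thm-main}: reduction to $H$}

\subsubsection{} By \cite[Theorem 3.1]{Iw18}, a continuous symmetric monoidal functor out of $\Rep(\op{GL}_n)$ is determined by the image of the standard representation. Proposition \ref{prop-constant} thus shows that the composite
$$
\Rep(\op{GL}(V))\rightarrow\Rep(H)\rightarrow\bB\otimes\Dmod(U)
$$
is locally given by a constant local system. Theorem \ref{thm-main} now follows from the next lemma.

\begin{lem}\label{lem-reduction}
Let $H_1\subset H_2$ be reductive groups and $\sigma$ an $H_2$-local system on $U_K$. Any factorization of the constant functor $\Rep(H_2)\rightarrow\bB\otimes\Dmod(U)$ through $\Rep(H_1)$ is locally given by a reduction of $\sigma$ to $H_1$.
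\end{lem}
\begin{proof}
The variety $H_2/H_1$ is affine, and $\Rep(H_1)$ is the category of modules over its coordinate ring in $\Rep(H_2)$. Let $\sO_\sigma$ be the twist of this ring by $\sigma$. It is a direct sum of connections. The factorization amounts to a map of commutative algebras $\sO_\sigma\rightarrow\one$ in $\bB\otimes\Dmod(U)$.

Let $\op{Lis}\subset\Dmod(U_K)$ be generated by the connections. They are compact, so $\bB\otimes_K\op{Lis}$ is a full subcategory of $\bB\otimes\Dmod(U)$. The unit functor $\Vect_K\rightarrow\op{Lis}$ has a left adjoint, de Rham homology, which takes a connection to a finite-dimensional complex in degrees $-1$ and $0$. The unit functor on commutative algebras has a left adjoint too. It commutes with base change to $\bB$, as one checks on free algebras. So there is a connective commutative DG $K$-algebra $R$, independent of $\bB$, such that maps $\sO_\sigma\rightarrow\one$ correspond to maps $R\rightarrow\op{End}(\one_{\bB})$.

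The derived scheme $\op{Spec}R$ classifies reductions of $\sigma$ to $H_1$. The ring $\op H^0(R)$ is a quotient of a fiber of $\sO_\sigma$, so it is of finite type. The cotangent complex of $R$ is the de Rham homology of the universal twist of $(\mathfrak h_2/\mathfrak h_1)^\vee$. This twist is a direct summand of $(\mathfrak h_2^\vee)_\sigma\otimes R$, so the cotangent complex is perfect of amplitude $[-1,0]$. Hence $R$ is quasi-smooth, and in particular bounded. We conclude by \S\ref{sec-constant}, with $R_0=\op H^0(R)$.
\end{proof}

\subsection{The unramified case}\label{sec-unramified}

\subsubsection{} Finally, we prove Corollary \ref{corx-unramified}. Let $N=0$, and let $\bA_X$ be the $\sG_Z$-twisted version of $\bA$ over the whole curve. It acts on $\bC$. Choose a cover of $X$ by two affine opens $U_1$ and $U_2$, with a trivialization of $\sG_Z$ on each.

For $c\in\bC$, the functor $\bA_X\rightarrow\bC$, $a\mapsto a\cdot c$, defines a test category for both $U_1$ and $U_2$. All its refinements receive $\bA_X$, and their functors to $\bC$ are $\bA_X$-linear. By Theorem \ref{thm-main}, applied twice, the universal twisted local system is locally constant over $U_1$ and over $U_2$.

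Its gluing datum is then an isomorphism between two constant $H$-local systems on $U_1\cap U_2$. This isomorphism is locally constant by Lemma \ref{lem-reduction}, applied to the diagonal $H\subset H\times H$. So locally the functor from $\bA_X$ factors through the fiber at a $\sG_Z$-twisted local system on $X$.

As in the proof of Theorem \ref{thmx-main}, it follows that $\bC$ is generated by eigensheaves for $\bA_X$. The kernel of the quotient functor $\bA_X\rightarrow\QCoh(\op{LocSys}_H^{\sG_Z}(X))$ therefore acts by zero. \qed(Corollary \ref{corx-unramified})

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV} D.~Arinkin, D.~Gaitsgory, D.~Kazhdan, S.~Raskin, N.~Rozenblyum, Y.~Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BBE02]{BBE02} A.~Beilinson, S.~Bloch, H.~Esnault, \emph{$\varepsilon$-factors for Gauss--Manin determinants}, Mosc. Math. J. 2 (2002).

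\bibitem[BD01]{BD01} J.-L.~Brylinski, P.~Deligne, \emph{Central extensions of reductive groups by $\mathbf K_2$}, Publ. Math. IH\'ES 94 (2001).

\bibitem[De02]{De02} P.~Deligne, \emph{Cat\'egories tensorielles}, Mosc. Math. J. 2 (2002).

\bibitem[DG13]{DG13} V.~Drinfeld, D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).

\bibitem[Fa24]{Fa24} J.~F\ae rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem[FL10]{FL10} M.~Finkelberg, S.~Lysenko, \emph{Twisted geometric Satake equivalence}, J. Inst. Math. Jussieu 9 (2010).

\bibitem[FGV02]{FGV02} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Ga04]{Ga04} D.~Gaitsgory, \emph{On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. 160 (2004).

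\bibitem[Ga15]{Ga15} D.~Gaitsgory, \emph{Outline of the proof of the geometric Langlands conjecture for $GL_2$}, Ast\'erisque 370 (2015).

\bibitem[GL16]{GL16} D.~Gaitsgory, S.~Lysenko, \emph{Parameters and duality for the metaplectic geometric Langlands theory}, Selecta Math. 24 (2018); corrected version, arXiv:1608.00284.

\bibitem[Iw18]{Iw18} I.~Iwanari, \emph{Tannaka duality and stable infinity-categories}, J. Topol. 11 (2018); arXiv:1409.3321.

\bibitem[La18]{La18} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).

\bibitem[NY19]{NY19} D.~Nadler, Z.~Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019).

\bibitem[Ne92]{Ne92} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[Pa26]{Pa26} J.~Park, \emph{Spectral action in Betti metaplectic Langlands}, arXiv:2611.19626.

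\bibitem[Re12]{Re12} R.~Reich, \emph{Twisted geometric Satake equivalence via gerbes on the factorizable Grassmannian}, Represent. Theory 16 (2012).

\bibitem[TZ19]{TZ19} J.~Tao, Y.~Zhao, \emph{Extensions by $\mathbf K_2$ and factorization line bundles}, arXiv preprint (2019).

\bibitem[Zh24]{Zh24} Y.~Zhao, \emph{Spectral decomposition of genuine cusp forms over global function fields}, Compos. Math. 160 (2024); updated version, arXiv:2302.13023.

\end{thebibliography}

\end{document}
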